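# The Hochschild–Kostant–Rosenberg theorem for locally reductive derived Artin stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Hochschild–Kostant–Rosenberg (HKR) theorem of Fu, Porta, Scherotzke and Sibilla from strongly tame derived Deligne–Mumford (DM) stacks to locally reductive derived Artin stacks, over a noetherian ring of any characteristic. The orbifold inertia is replaced by the category of maps from stacks $S\times BD$, with $S$ affine and $D$ diagonalizable. Under a tameness condition, which is empty in characteristic zero, the loop stack is the algebraization of the colimit of the loop stacks of these charts. Consequently Hochschild homology, with no completion, has a complete multiplicative filtration whose graded pieces are differential forms with coefficients in representation rings. For quotients of affine schemes by $GL_n$ over a field, we determine exactly when the geometric theorem holds.

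## 1. Introduction

The HKR theorem describes the loop space $\mathscr LX=X\times_{X\times X}X$ in terms of differential forms. Fu, Porta, Scherotzke and Sibilla [FPSS] proved it for derived DM stacks that are *strongly tame*, meaning that the orders of all stabilizers are invertible in the base ring $k$. For Artin stacks they note that only a formal statement is available, and that they know of no evidence for a better one. We prove a global statement. It goes beyond theirs in four directions:

1. stabilizers may have positive dimension, and need not be reductive at non-closed points;
2. stabilizers may be non-reduced, and tame stacks that are not strongly tame are allowed;
3. we obtain a complete HKR filtration in every characteristic;
4. we show that a tameness hypothesis is necessary, and find the exact one for affine quotients over a field.

### 1.1. Historical context

For a derived scheme in characteristic zero, Ben-Zvi and Nadler [BN] stated the theorem as an equivalence $\mathsf T[-1]X\simeq\mathscr LX$. In general one only has a filtration on $\mathsf{HH}(X)=\Gamma(\mathscr LX,\mathcal O)$, with graded pieces $\Gamma(X,\wedge^i\mathbb L_X)[i]$; see [MRT]. Smooth quotients by finite groups were treated in [ACH]. The main theorem of [FPSS] is an equivalence
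$$\mathbf{Map}(\mathrm{Aff}(S^1),\mathsf IX)\xrightarrow{\ \sim\ }\mathscr LX,\qquad \mathsf IX=\operatorname*{colim}_{r\text{ invertible in }k}\mathbf{Map}(BC_r,X),\tag{1.1}$$
for strongly tame DM stacks. In characteristic zero its source is $\mathsf T[-1]\mathsf IX$.

For Artin stacks (1.1) is false. Indeed $\mathscr LB\mathbb G_m=\mathbb G_m\times B\mathbb G_m$, while $\mathsf IB\mathbb G_m$ sees only roots of unity. In characteristic zero, various completions of $\mathscr LX$ have been described: along constant loops in [BN], and over a semisimple conjugacy class in [Ch]; see also [BCHN]. For quotient stacks with nice stabilizers, Elmanto, Kubrak and Sosnilo [EKS] show that the limit of $\mathsf{HH}(S)$ over affine schemes $S\to X$ is the completion of $\mathsf{HH}(X)$ at the augmentation ideal. Our aim is to describe $\mathscr LX$ itself.

### 1.2. Orbifold charts

**Definition 1.1.** A *chart* is a stack $U=S\times BD$, with $S$ a derived affine scheme and $D$ a diagonalizable group. Charts span a full subcategory $\mathsf{Orb}$ of derived stacks. For an Artin stack $X$, define a prestack and a complex
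$$\mathscr L^{\mathrm{orb}}X=\operatorname*{colim}_{S\times BD\to X}\mathscr LS\times D\times BD,\qquad \Omega^i_{\mathrm{orb}}(X)=\lim_{S\times BD\to X}\Gamma(S,\wedge^i\mathbb L_S)\otimes_k\mathcal O(D),$$
both indexed by $\mathsf{Orb}_{/X}$. Since $\mathscr LU=\mathscr LS\times D\times BD$, there is a canonical map
$$\exp\colon\mathscr L^{\mathrm{orb}}X\longrightarrow\mathscr LX.$$

The transition maps are specified in §3.1. Note that $\mathcal O(D)$ is the representation ring of $D$ tensored with $k$, and that $\mathscr LS=\mathsf T[-1]S$ in characteristic zero.

**Definition 1.2.** An Artin stack is *fundamental* if it is of the form $[Y/GL_n]$ with $Y$ derived affine. It is *locally reductive* if it is covered by affine étale morphisms from fundamental stacks. It is *quasi-tame* if, for each prime $p$, one of the following holds:

- (a) no stabilizer of a geometric point has a component group of order divisible by $p$;
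- (b) all stabilizers of geometric points of characteristic $p$ are linearly reductive.

The first two notions are variants of those in [AHR2, AHH]. Quasi-tameness is automatic over $\mathbb Q$. It also holds for strongly tame stacks and for the tame stacks of [AOV].

### 1.3. Geometric HKR theorem

**Theorem 1.3.** *Let $X$ be a locally reductive, quasi-tame derived Artin stack over a noetherian ring $k$.*

1. *Pullback along $\exp$ is an equivalence on almost perfect complexes:*
$$\mathsf{APerf}(\mathscr LX)\xrightarrow{\ \sim\ }\lim_{S\times BD\to X}\mathsf{APerf}(\mathscr LS\times D\times BD).$$
2. *For every fundamental stack $\mathcal Y$, we have $\operatorname{Map}(\mathscr LX,\mathcal Y)\simeq\operatorname{Map}(\mathscr L^{\mathrm{orb}}X,\mathcal Y)$. In particular, if $X$ is fundamental, then $\mathscr LX$ is the colimit of the stacks $\mathscr LS\times D\times BD$ in the category of fundamental stacks.*

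Over a field of characteristic zero, this covers every quasi-compact stack with affine diagonal and reductive stabilizers at closed points. Over any field, or over $\mathbb Z$, it covers quasi-compact stacks with affine diagonal and a good moduli space (Example 3.3).

For a strongly tame DM stack, the sheafification of $\exp$ is the map (1.1) (Proposition 3.4). Thus Theorem 1.3 gives back the theorem of [FPSS] when $k$ is noetherian and the diagonal is affine. For Artin stacks, $\exp$ is usually not surjective: for $BGL_2$ it misses all non-semisimple loops. The theorem says that these are recovered by algebraization.

### 1.4. The HKR filtration

**Theorem 1.4.** *Let $X$ be as in Theorem 1.3, or more generally let $X$ admit a proper representable morphism to such a stack. Then*
$$\mathsf{HH}(X)\simeq\lim_{S\times BD\to X}\mathsf{HH}(S)\otimes_k\mathcal O(D).\tag{1.2}$$
*Moreover $\mathsf{HH}(X)$ has a functorial, complete, multiplicative, $S^1$-equivariant decreasing filtration indexed by $i\geq0$, with*
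$$\operatorname{gr}^i\mathsf{HH}(X)\simeq\Omega^i_{\mathrm{orb}}(X)[i].$$

For example, this applies to $[Y/GL_n]$ for every proper $Y$, with no condition on stabilizers. For strongly tame DM stacks, $\Omega^i_{\mathrm{orb}}(X)=\Gamma(\mathsf IX,\wedge^i\mathbb L_{\mathsf IX})$. For smooth affine quotients, §6.1 expresses it through the Hodge cohomology of fixed loci. The filtration has no functorial splitting, even over $\mathbb Q$ (Warning 5.1).

### 1.5. Sharpness

**Theorem 1.5.** *Let $k$ be a field and let $X=[Y/GL_n]$ be fundamental. Then $\exp^*$ is an equivalence on almost perfect complexes if and only if, for every $y\in Y(\bar k)$ with closed orbit, the component group of the stabilizer of $y$ has order invertible in $k$.*

Local reductivity cannot be dropped, since (1.2) fails for $B\mathbb G_a$ (Example 6.3). In mixed characteristic it is not enough that each component group have order prime to the characteristic of its own point (Example 6.4). We do not obtain an exact criterion in mixed characteristic.

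### 1.6. Related works

Testing a stack against classifying stacks of abelian groups is an idea from equivariant topology; see [GH, GM]. The complexes $\Omega^i_{\mathrm{orb}}$ are a Hodge analogue of Bredon cohomology, and Theorem 1.4 is an analogue of Segal's spectral sequence [Se]. Section 4.1 adapts his localization theorem, whose loop space form is in [Ch]. To reach non-semisimple loops we combine Kempf's theory of instability [Ke] with the derived $h$-descent of Halpern-Leistner and Preygel [HLP].

The stack $\mathsf IX$ is studied for Artin stacks in [Ki], and other equivariant loop spaces in [BK]. A filtration for DM stacks is announced in [FPSS].

**Conventions.** The ring $k$ is noetherian. Derived rings are animated rings. We write $\mathsf{dAff}$ for the derived affine schemes almost of finite presentation over $k$; all affine schemes in the definitions above lie in it. A prestack is a presheaf of spaces on $\mathsf{dAff}$, and $\mathsf{APerf}(\mathcal Y)=\lim_{W\to\mathcal Y}\mathsf{APerf}(W)$. Artin stacks are derived $1$-stacks, locally almost of finite presentation. A diagonalizable group is $\operatorname{Spec}k[M]$, with $M$ a finitely generated abelian group. We say that $X$ *satisfies HKR* if conclusion (1) of Theorem 1.3 holds.

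## 2. Preliminaries on almost perfect complexes

### 2.1. Descent and excision

**Recollection 2.1.** A morphism in $\mathsf{dAff}$ is an *$h$-cover* if its truncation is universally submersive. An example is the inclusion of the reduced truncation. We use three facts.

1. $\mathsf{APerf}$ satisfies descent along the derived Čech nerve of an $h$-cover [HLP].
2. A morphism of classical schemes in $\mathsf{dAff}$ is an $h$-cover if every point of the target with values in a complete discrete valuation ring with algebraically closed residue field lifts [Ry1, §2].
3. If $R_0\to R_{01}\leftarrow R_1$ are surjective on $\pi_0$, then $\mathsf{APerf}$ takes $R_0\times_{R_{01}}R_1$ to the fiber product of categories [Lu, Theorem 16.2.0.2 and Proposition 16.2.3.1].

Let $f\colon\mathcal Y_0\to\mathcal Y$ be a map of prestacks with Čech nerve $\mathcal Y_\bullet$. Write $\operatorname{im}_h(f)\subset\mathcal Y$ for the subprestack of points that lift $h$-locally. By (1),
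$$\mathsf{APerf}(\operatorname{im}_hf)\simeq\operatorname{Tot}\mathsf{APerf}(\mathcal Y_\bullet).\tag{2.1}$$

**Lemma 2.2.** *Let $R$ be a noetherian derived ring and $(R_m)$ a tower of noetherian $R$-algebras. Assume that:*

1. *$E\simeq\lim_mE\otimes_RR_m$ for every almost perfect $E$;*
2. *for $m\gg0$, the map $\pi_0R_{m+1}\to\pi_0R_m$ is surjective with nilpotent kernel.*

*Then $\Phi\colon\mathsf{APerf}(R)\to\lim\mathsf{APerf}(R_m)$ is an equivalence. The same holds for graded rings and modules.*

*Proof.* Condition (1) gives full faithfulness. We may assume that (2) holds for all $m$. Let $E=(E_m)$ be a compatible system, shifted so that $E_1$ is connective. By Nakayama's lemma all $E_m$ are connective, and the transition maps are surjective on $\pi_0$. So finitely many generators of $\pi_0E_1$ lift to $\pi_0\lim E_m$, and they generate every $\pi_0E_m$. This gives a finite free $P_0$ and a map $\Phi(P_0)\to E$ with $1$-connective cofiber.

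Suppose that $\Phi(P_n)\to E$ has $(n+1)$-connective cofiber $C$. In the same way, choose a finite free $F$ and a map $\Phi(F)[n+1]\to C$ with $(n+2)$-connective cofiber. The induced map $\Phi(F)[n]\to\Phi(P_n)$ comes from a map $F[n]\to P_n$; let $P_{n+1}$ be its cofiber. Then $\operatorname{colim}P_n$ is almost perfect, with image $E$. ∎

**Lemma 2.3.** *Let $\mathcal Z\to\mathcal Y$ be a closed immersion of Artin stacks. Suppose that it becomes an equivalence after inverting a nonempty countable set $\Sigma$ of functions on $\mathcal Y$. Let $\widehat{\mathcal Y}\subset\mathcal Y$ and $\widehat{\mathcal Z}\subset\mathcal Z$ consist of the points on which some finite product of elements of $\Sigma$ is nilpotent. Then*
$$\mathsf{APerf}(\mathcal Y)\simeq\mathsf{APerf}(\mathcal Z)\times_{\mathsf{APerf}(\widehat{\mathcal Z})}\mathsf{APerf}(\widehat{\mathcal Y}).$$

*Proof.* Writing $\mathcal Y$ as a colimit of affines, we may assume $\mathcal Y=\operatorname{Spec}R$ and $\mathcal Z=\operatorname{Spec}R'$. Choose a sequence $s_1,s_2,\dots$ in $\Sigma$ in which each element occurs infinitely often, and put $f_m=s_1\cdots s_m$. With derived quotients, $\widehat{\mathcal Y}=\operatorname{colim}\operatorname{Spec}(R/f_m)$. Indeed, the fiber of this colimit over $R\to B$ is the space of paths from $1$ to $0$ in $B[\Sigma^{-1}]$.

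By Recollection 2.1(3), the right side of the statement is therefore $\lim\mathsf{APerf}(R_m)$, where $R_m=R'\times_{R'/f_m}R/f_m$. Let $K$ be the fiber of $R\to R'$. The fibers of the maps $R\to R_m$ form the tower
$$\cdots\xrightarrow{s_3}K\xrightarrow{s_2}K.$$
For almost perfect $E$, each $\pi_j(E\otimes_RK)$ is finitely generated and $\Sigma$-torsion. So the tower tensored with $E$ is pro-zero on each homotopy group. Also $\pi_0R_m=\pi_0R$ for $m\gg0$. Now apply Lemma 2.2. ∎

### 2.2. Contractions

Call a subprestack $\mathcal Y^\circ\subset\mathcal Y$ *dense* if $\mathsf{APerf}(\mathcal Y)\to\mathsf{APerf}(\mathcal Y^\circ)$ is an equivalence. Let $\Theta=[\mathbb A^1/\mathbb G_m]$, and let $\widehat\Theta\subset\Theta$ be the locus where the coordinate $t$ is nilpotent.

For every prestack $\mathcal S$, the subprestack $\widehat\Theta\times\mathcal S\subset\Theta\times\mathcal S$ is dense. It suffices to check this standard fact for $\mathcal S=\operatorname{Spec}R$, where it is the graded case of Lemma 2.2 for $R[t]\to R[t]/t^m$. Condition (1) holds because the weights of a finitely generated graded $\pi_0R[t]$-module are bounded below.

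**Lemma 2.4.** *Let $a\colon\Theta\times\mathcal S\to\mathcal S$ restrict to the identity at $t=1$. Suppose that $a$ maps both $\Theta\times\mathcal S^\circ$ and $\widehat\Theta\times\mathcal S$ into a subprestack $\mathcal S^\circ$. Then $\mathcal S^\circ$ is dense.*

*Proof.* Let $j$ be the inclusion, and let $r$ be the composite
$$\mathsf{APerf}(\mathcal S^\circ)\xrightarrow{a^*}\mathsf{APerf}(\widehat\Theta\times\mathcal S)\simeq\mathsf{APerf}(\Theta\times\mathcal S)\xrightarrow{t=1}\mathsf{APerf}(\mathcal S).$$
For $E$ on $\mathcal S$, the unique extension of $a^*j^*E$ is $a^*E$. Hence $rj^*\simeq\mathrm{id}$. For $E$ on $\mathcal S^\circ$, the extension of $a^*E$ restricts on $\Theta\times\mathcal S^\circ$ to the pullback of $E$ along $a$, since the two agree on $\widehat\Theta\times\mathcal S^\circ$. Hence $j^*r\simeq\mathrm{id}$. ∎

**Lemma 2.5.** *Let $\mathcal S\to\mathcal Y$ be a proper, representable, surjective morphism of Artin stacks, and let $\mathcal Y^\circ\subset\mathcal Y$ be a subprestack. If its preimage $\mathcal S^\circ$ is dense, then so is $\mathcal Y^\circ$.*

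*Proof.* Let $\mathcal S_\bullet$ be the Čech nerve. By $h$-descent, we must compare the totalizations of $\mathsf{APerf}(\mathcal S_\bullet)$ and $\mathsf{APerf}(\mathcal S^\circ_\bullet)$. Neither changes if we keep in degree $n$ only the objects $q^*E$, where $E$ is in degree $0$ and $q\colon\mathcal S_n\to\mathcal S$ is one of the projections.

On these full subcategories, restriction is essentially surjective by assumption. Since $q$ is proper and representable, $q_*$ preserves almost perfect complexes and commutes with base change. Therefore
$$\operatorname{Hom}_{\mathcal S_n}(q^*E,E')=\operatorname{Hom}_{\mathcal S}(E,q_*E')=\operatorname{Hom}_{\mathcal S^\circ}(E,q_*E')=\operatorname{Hom}_{\mathcal S_n^\circ}(q^*E,E'),$$
so restriction is also fully faithful. ∎

## 3. Orbifold charts for derived Artin stacks

### 3.1. Descent

For a chart $U=S\times BD$ we have $S=\operatorname{Spec}\Gamma(U,\mathcal O)$. So $S$ is functorial in $U$, and hence so is $\mathscr LU\times_{\mathscr LS}S=S\times D\times BD$. This makes
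$$\Omega^i(U)=\Gamma(S,\wedge^i\mathbb L_S)\otimes_{\mathcal O(S)}\Gamma(\mathscr LU\times_{\mathscr LS}S,\mathcal O)=\Gamma(S,\wedge^i\mathbb L_S)\otimes_k\mathcal O(D)$$
a functor, which is the one used in Definition 1.1.

Give $\mathsf{Orb}$ the topology induced by étale covers of $S$. Then $\Omega^i$ and $\mathsf A\colon U\mapsto\mathsf{APerf}(\mathscr LU)$ are sheaves. For a sheaf $\mathcal F$ and a presheaf of spaces $P$, put $\mathcal F(P)=\lim_{U\to P}\mathcal F(U)$. This turns colimits into limits and depends only on the sheafification of $P$. Write $h_X=\operatorname{Map}(-,X)$, so that
$$\mathsf A(h_X)=\mathsf{APerf}(\mathscr L^{\mathrm{orb}}X),\qquad\Omega^i(h_X)=\Omega^i_{\mathrm{orb}}(X).$$
Charts satisfy HKR, and so do disjoint unions of stacks that satisfy HKR.

For $f\colon X_0\to X$, let $h_X^f\subset h_X$ consist of the maps that lift locally to $X_0$. Call $f$ an *orbifold cover* if $h_X^f=h_X$.

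**Lemma 3.1.** *Let $X_\bullet$ be the Čech nerve of $f$. Then $\mathcal F(h^f_X)\simeq\operatorname{Tot}\mathcal F(h_{X_\bullet})$ for every sheaf $\mathcal F$. If every $X_n$ satisfies HKR, then pullback gives*
$$\mathsf{APerf}(\operatorname{im}_h\mathscr Lf)\simeq\mathsf A(h_X^f).$$

*Proof.* Both $X\mapsto h_X$ and $\mathscr L$ preserve fiber products. The first claim is therefore descent along $h_{X_0}\to h_X^f$. The second follows from the first and (2.1). ∎

### 3.2. Locally reductive stacks

The following construction is borrowed from étale dévissage [Ry2].

**Lemma 3.2.** *Let $X$ be locally reductive. There is a representable étale orbifold cover $f\colon X_0\to X$ such that $\mathscr Lf$ is étale and surjective, and every $X_n$ is a disjoint union of fundamental stacks.*

*Proof.* Let $V\to X$ be affine and étale, with $V$ affine over $BGL_n$. For $d\geq1$, let $V_d$ be the complement of the diagonals in the $d$-fold fiber product of $V$ over $X$. It is open and closed there. Put $V^{[d]}=[V_d/\mathfrak S_d]$. The action is free relative to $X$, so $V^{[d]}\to X$ is affine and étale.

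The map $V_d\to BGL_n^d$ is affine, hence so is $V^{[d]}\to B(GL_n\wr\mathfrak S_d)$. Since $GL_{nd}/(GL_n\wr\mathfrak S_d)$ is affine, $V^{[d]}$ is fundamental. Let $X_0$ be the disjoint union of the $V^{[d]}$, for all $d$ and all $V$ in a cover of $X$. A fiber product of such stacks over $X$ is affine over one of them, so it is fundamental.

Let $x$ be a geometric point of $X$, and choose $V$ whose fiber over $x$ has $d\geq1$ points. The whole fiber is a point of $V^{[d]}$ fixed by the stabilizer of $x$. Thus the étale map $\mathscr Lf$ is surjective.

Finally, let $S\times BD\to X$ send a geometric point $s$ to $x$. The pullback of $V^{[d]}$ is $[S'/D]$, with $S'$ étale over $S$. Fixed loci of diagonalizable groups in smooth schemes are smooth. Applying this on truncations, the fixed locus of $D$ is open in $S'$. It contains a point over $s$, so the chart lifts on an étale neighborhood of $s$. ∎

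**Example 3.3.** Let $X$ be quasi-compact with affine diagonal, and suppose that its closed points have linearly reductive stabilizers. Assume that $k$ is a field, or that these stabilizers are nice, that is, have identity component of multiplicative type. The latter is automatic at points of positive characteristic, hence over $\mathbb Z$. Then $X$ is locally reductive by the local structure theorem [AHR2, Theorem 1.1] and its derived form [AHHR, Theorem 1.13].

If the truncation of $X$ has a good moduli space, then $X$ is quasi-tame. Indeed, by [AHR1, Theorem 4.12] each stabilizer in a geometric fiber embeds in a linearly reductive one. In characteristic $p$, subgroups of linearly reductive groups are linearly reductive, so (b) holds.

Fundamental stacks with connected stabilizers are quasi-tame over any $k$. Examples are the derived stacks of quiver representations and of $GL_n$-local systems.

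### 3.3. Comparison with the orbifold inertia

**Proposition 3.4.** *Let $X$ be a strongly tame DM stack. Then the étale sheafification of $\exp$ is the map (1.1), and $\Omega^i_{\mathrm{orb}}(X)\simeq\Gamma(\mathsf IX,\wedge^i\mathbb L_{\mathsf IX})$.*

*Proof.* Let $\mathsf{Orb}'$ consist of the charts with $D$ finite of order invertible in $k$. Every $D$ has a largest quotient $D'$ of this kind. We claim that
$$\operatorname{Map}(S\times BD',X)\simeq\operatorname{Map}(S\times BD,X).$$
For classical $S$, this says that every homomorphism $D_S\to\operatorname{Aut}(x)$ kills $\ker(D\to D')$. The unit section of $\operatorname{Aut}(x)$ is open, so this can be checked on geometric fibers, where it follows from strong tameness. The general case follows along the Postnikov tower of $S$, because pullback along $S\times BD\to S\times BD'$ is fully faithful on quasi-coherent complexes.

Thus $\mathsf{Orb}'_{/X}$ is reflective in $\mathsf{Orb}_{/X}$, hence cofinal. The colimits below are taken over it.

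If $r$ is invertible and $W\in\mathsf{dAff}$ carries a primitive $r$-th root of unity, then $W\times BC_r$ lies in $\mathsf{Orb}'$. Hence
$$\operatorname{colim}_U\operatorname{Map}(W\times BC_r,U)=\operatorname{Map}(W\times BC_r,X).$$
It follows that $\mathsf IX=\operatorname{colim}_U\mathsf IU$ in étale sheaves. Now $\mathsf IU=S\times D\times BD$ is étale over $S$, and $\Gamma(-,\wedge^i\mathbb L)$ turns colimits of sheaves into limits. This proves the second assertion.

On strongly tame DM stacks, $\mathbf{Map}(\mathrm{Aff}(S^1),-)$ satisfies étale codescent. This is the argument of [FPSS, §3.3]: $\mathrm{Aff}(S^1)$ classifies a group with pro-unipotent geometric fibers, and these map trivially to tame stabilizers. So this functor agrees with the colimit-preserving extension of $W\mapsto\mathscr LW$ from affines to sheaves. Therefore
$$\mathbf{Map}(\mathrm{Aff}(S^1),\mathsf IX)=\operatorname{colim}_U\mathbf{Map}(\mathrm{Aff}(S^1),\mathsf IU)=\operatorname{colim}_U\mathscr LU.$$
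The last identification is (1.1) for $U$. By naturality, (1.1) for $X$ becomes $\exp$. ∎

## 4. The geometric HKR theorem

### 4.1. Quotients by diagonalizable groups

**Proposition 4.1.** *Let $H$ be diagonalizable. Every Artin stack $X$ that is affine over $BH$ satisfies HKR.*

*Proof.* If $H$ is trivial, $X$ is a chart. Otherwise embed $H$ in a split torus $T$. By noetherian induction on subgroups of its character lattice, we may assume the result for $H_\chi=\ker\chi$, for every nontrivial character $\chi$ of $H$. Write $X=[\operatorname{Spec}A/H]$, with $A$ graded by the characters of $H$.

*Step 1: the fixed locus.* The functor giving a derived ring the trivial grading has a left adjoint $A\mapsto A_H$. It sends $k[x]$ to $k$ if $x$ has nontrivial weight, and to $k[x]$ otherwise. The ring $A$ is built from $k$ by attaching finitely many homogeneous cells in each dimension, so $A_H$ is almost of finite presentation. Thus $F=\operatorname{Spec}A_H\times BH$ is a chart. The maps $F\to X$ and $\mathscr LF\to\mathscr LX$ are closed immersions.

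Let $\Sigma$ be the set of functions $1-\chi$ on $\mathscr LBH=H\times BH$, for $\chi$ nontrivial. We claim:

- (i) $\mathscr LF\to\mathscr LX$ is an equivalence after inverting $\Sigma$;
- (ii) if $U=S\times BD\to BH$ induces a surjection $D\to H$, then $\operatorname{Map}_{BH}(U,F)\simeq\operatorname{Map}_{BH}(U,X)$.

Both claims are stable under colimits in $A$. So we may take $A=k[x]$, with $x$ of nontrivial weight $\chi$. Then $\mathscr LX$ is cut out in $[H\times\mathbb A^1/H]$ by $(1-\chi)x$, which gives (i). In (ii), $\operatorname{Map}_{BH}(U,X)$ is the space of sections of a line bundle of nontrivial $D$-weight, so it is contractible.

*Step 2: proper subgroups.* Let $f\colon X_0\to X$ be the disjoint union of the stacks $X\times_{BT}BH_\chi$. Each is a torsor over $X$ under the split torus $T/H_\chi$, and is affine over $BH_\chi$. By induction, all terms of the Čech nerve satisfy HKR.

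A chart with connected $S$ lifts Zariski locally to $X_0$ exactly when $D\to H$ is not surjective. Write $h'_X=h^f_X$.

We also have $\operatorname{im}_h\mathscr Lf=\widehat{\mathscr LX}$, in the notation of Lemma 2.3. Indeed, suppose that $\prod_j(1-\chi_j)$ is nilpotent on $W\to\mathscr LX$. The classical closed subschemes $\chi_j=1$ form an $h$-cover of $W$, and the loop lifts Zariski locally on each. The reverse inclusion holds because $W$ is quasi-compact. Lemma 3.1 now gives $\mathsf A(h'_X)\simeq\mathsf{APerf}(\widehat{\mathscr LX})$. The same applies to $F$.

*Step 3: gluing.* By (ii), the map $h_F\sqcup_{h'_F}h'_X\to h_X$ is an equivalence on connected charts, hence after sheafification. Therefore
$$\mathsf A(h_X)\simeq\mathsf{APerf}(\mathscr LF)\times_{\mathsf{APerf}(\widehat{\mathscr LF})}\mathsf{APerf}(\widehat{\mathscr LX}).$$
By (i) and Lemma 2.3, this is $\mathsf{APerf}(\mathscr LX)$. ∎

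### 4.2. Degenerating loops

Let $G=GL_n$, let $T$ be its diagonal torus, and let $X=[Y/G]$ be fundamental. The truncation of $\mathscr LX$ is $[Z/G]$, where
$$Z=\{(y,g)\in\mathrm t_0Y\times G: gy=y\}.$$
For a cocharacter $\lambda$, let $L_\lambda$ be its centralizer. Let $P_\lambda$ be the parabolic subgroup of those $g$ for which $g_t=\lambda(t)g\lambda(t)^{-1}$ extends to $t=0$.

**Lemma 4.2.** *Let $K$ be an algebraically closed field over $k$. Let $m$ be a common multiple of the numbers $|\pi_0G_y|$, for $y\in Y(K)$ with closed orbit. For every $z\in Z(K)$ there is a cocharacter $\lambda$ of $G_K$ such that $\lim_{t\to0}\lambda(t)z=(y_0,g_0)$ exists and $g_0^{m^2}$ is central in $L_\lambda$.*

*Proof.* We use Kempf's theorem [Ke, Theorem 3.4 and Corollary 3.5] in the following form. If a point $v$ of an affine $G_K$-scheme of finite type has non-closed orbit, there is a cocharacter $\mu$ such that $\lim\mu(t)v$ exists and has closed orbit, and $G_v(K)\subset P_\mu(K)$.

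Choose $\mu$ such that $z_0=\lim\mu(t)z=(y_0,g_0)$ has closed orbit. Then $y_0$ has closed orbit too. Otherwise, Kempf's cocharacter for $y_0$ would have $g_0$ in its parabolic subgroup, and would degenerate $z_0$ out of its orbit. Consequently $H=(G_{y_0})_{\mathrm{red}}$ has reductive identity component [Ri].

Every automorphism of $H^0$ preserves a Borel subgroup [St, Theorem 7.2]. So $g_0$ normalizes a Borel subgroup $B\subset H^0$. Choose a maximal torus $T_1\subset B$. Write $g_0=uw$, with $u$ in the unipotent radical of $B$ and $w\in H$ normalizing both $B$ and $T_1$. The sum of the positive coroots commutes with $w$ and contracts $u$ to $1$. Thus $(y_0,w)$ lies in the closure of the orbit of $z_0$, hence in the orbit.

The element $w^m\in H^0$ normalizes $B$ and $T_1$, so it lies in $T_1$. The homomorphism $x\mapsto\prod_{j=0}^{m-1}w^jxw^{-j}$ maps $T_1$ onto a torus commuting with $w$, and sends $w^m$ to $w^{m^2}$. It follows that $g_0^{m^2}$ lies in a torus of the reduced stabilizer $C$ of $z_0$. Being central in $C$, it lies in every maximal torus of $C$.

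Choose a maximal torus $T_2\subset C$ containing the image of $\mu$. Embed $Z_K$ equivariantly in a representation. Then $z-z_0$ is a sum of $T_2$-weight vectors whose weights are positive on $\mu$. The cocharacters of $T_2$ positive on these weights form a nonempty open cone. This cone contains a $\lambda$ with $L_\lambda=Z_G(T_2)$, and such a $\lambda$ has the required properties. ∎

**Lemma 4.3.** *Let $R$ be a complete discrete valuation ring over $k$ with algebraically closed residue field, and let $(y,g)\in Z(R)$. Then $g$ is conjugate into $T(R)$ in each of the following cases:*

1. *$g\in L_\lambda(R)$ for a cocharacter $\lambda$ of $T$, and $g^N$ is central in $L_\lambda$ for some $N$ invertible in $R$;*
2. *the residue characteristic is positive, and the stabilizer of the special point of $y$ is linearly reductive.*

*Proof.* In case (1), $g$ satisfies an equation $g^N=c$ on each block, with $c$ a unit. By Hensel's lemma, $x^N-c$ splits into pairwise comaximal linear factors.

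In case (2), let $\Gamma\subset G_R$ be the schematic closure of the subgroup generated by $g$ in the generic fiber. It is a flat commutative group scheme fixing $y$. Its special fiber is a commutative subgroup of a linearly reductive group in positive characteristic, so it is diagonalizable.

Flat infinitesimal deformations of groups of multiplicative type are of multiplicative type [SGA3, X.2.3]. Hence $\Gamma$ is diagonalizable modulo every power of the maximal ideal. The resulting weight decompositions are compatible. In the limit they decompose $R^n$ into summands on which $g$ is scalar. ∎

### 4.3. Fundamental stacks

**Proposition 4.4.** *Let $X=[Y/G]$ be fundamental. Let $m$ be the least common multiple of the numbers $|\pi_0G_y|$, where $y\in Y(\overline{\kappa(\mathfrak p)})$ has closed orbit and $\mathfrak p\in\operatorname{Spec}k$. Suppose that condition (b) of Definition 1.2 holds for every prime dividing $m$. Then $X$ satisfies HKR.*

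The integer $m$ exists because the geometric fibers of $Z\to\mathrm t_0Y$ have a bounded number of components.

*Proof.* A vector bundle on $S\times BD$ is a sum of line bundles locally on $S$. So $f\colon[Y/T]\to X$ is an orbifold cover. The terms $[(Y\times(G/T)^j)/T]$ of its Čech nerve satisfy HKR by Proposition 4.1. By Lemma 3.1, we must show that
$$\mathscr L^\circ X:=\operatorname{im}_h\mathscr Lf$$
is dense in $\mathscr LX$. A classical point $(y,g)$ lies in $\mathscr L^\circ X$ exactly when $g$ is $h$-locally conjugate into $T$.

*Step 1: a proper cover.* Put $N=m^2$. For a cocharacter $\lambda$ of $T$, let $Z_\lambda\subset Z$ be the closed subscheme where $\lim_{t\to0}\lambda(t)(y,g)=(y_0,g_0)$ exists and $g_0^N$ is central in $L_\lambda$. It is $P_\lambda$-stable, and
$$\mathcal S_\lambda=[Z_\lambda/P_\lambda]\longrightarrow\mathscr LX$$
is proper and representable.

This morphism depends only on the signs of $\lambda$ on the roots and on the weights of finitely many homogeneous generators of $\mathcal O(Z)$. So there are finitely many such morphisms, and the union of their images is closed. By Lemma 4.2, it contains the closed points of every fiber of $Z\to\operatorname{Spec}k$. Hence it is everything. By Lemma 2.5, it suffices to show that the preimage $\mathcal S^\circ_\lambda$ of $\mathscr L^\circ X$ is dense in $\mathcal S_\lambda$.

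*Step 2: a contraction.* Define $a\colon\Theta\times\mathcal S_\lambda\to\mathcal S_\lambda$ on objects by $(t,z)\mapsto\lambda(t)z$, which makes sense at $t=0$. Send the arrow $(c,p)\in\mathbb G_m\times P_\lambda$ from $(t,z)$ to $(ct,pz)$ to $\lambda(c)p_t$. This is a morphism of groupoids, and it is the identity at $t=1$. We check the two conditions of Lemma 2.4.

A point of $\widehat\Theta\times\mathcal S_\lambda$ is given $h$-locally by $t=0$ and $(y,g)\in Z_\lambda(R)$, with $R$ classical. Its image is $(y_0,g_0)$. Over a valuation ring as in Lemma 4.3, case (1) applies if the residue characteristic does not divide $m$, and case (2) applies otherwise. By Recollection 2.1(2), the scheme $\{h\in G:h^{-1}g_0h\in T\}$ is an $h$-cover of $\operatorname{Spec}R$. So the image lies in $\mathcal S_\lambda^\circ$.

A point of $\Theta\times\mathcal S^\circ_\lambda$ is given $h$-locally by $t\in R$ and $(y,g)\in Z_\lambda(R)$, with $g=hdh^{-1}$ and $d\in T(R)$. Let $U^-$ be the unipotent radical of the opposite parabolic. The translates of $U^-P_\lambda$ by permutation matrices cover $G$. After localizing and permuting the entries of $d$, we may therefore write $h^{-1}=up$, with $u\in U^-(R)$ and $p\in P_\lambda(R)$. Since $g\in P_\lambda(R)$, we get
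$$u^{-1}dud^{-1}\in P_\lambda\cap U^-=1.$$
Hence $g=p^{-1}dp$, and so $g_t=p_t^{-1}dp_t$. The image again lies in $\mathcal S^\circ_\lambda$. ∎

### 4.4. Proof of Theorem 1.3

*Part (1).* Take the cover $X_0\to X$ of Lemma 3.2. The stabilizers of $X_n$ are open subgroups of stabilizers of $X$, so $X_n$ is quasi-tame. By Proposition 4.4, each $X_n$ satisfies HKR. Since $\mathscr LX_0\to\mathscr LX$ is étale and surjective, Lemma 3.1 concludes.

*Part (2).* First let $\mathcal Y=BGL_n$. Suppose that $E\in\mathsf{APerf}(\mathscr LX)$ pulls back to a vector bundle of rank $n$. The locus where $E$ is not such a bundle is closed and misses the image of $\exp$. Its reduced structure sheaf is killed by $\exp^*$, so it is empty by (1). This proves the claim for $BGL_n$.

In general, $\mathcal Y=\operatorname{Spec}\mathcal B$ over $BGL_n$. Fix $e\colon\mathscr LX\to BGL_n$. The bar resolution of $\mathcal B$ by free algebras expresses the space of lifts of $e$ as a totalization of spaces $\operatorname{Map}(e^*F,\mathcal O)$, with $F\in\mathsf{QCoh}(BGL_n)$. By (1), these are unchanged by $\exp^*$ when $F$ is almost perfect. It remains to see that almost perfect complexes generate $\mathsf{QCoh}(BGL_n)$ under colimits.

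For this it suffices to map one nontrivially to any connective $F$ with $\pi_0F\neq0$. Start with a nonzero coherent $E_0\subset\pi_0F$. Given a bounded coherent $E_j\to\tau_{\leq j}F$, its composite to $\pi_{j+1}F[j+2]$ factors through $C[j+2]$ for some coherent $C\subset\pi_{j+1}F$. The fiber $E_{j+1}$ of $E_j\to C[j+2]$ maps to $\tau_{\leq j+1}F$. Then $\lim E_j\to F$ is the required map. ∎

**Remark 4.5.** Let $X$ be a strongly tame DM stack. If $X$ is fundamental, both sides of (1.1) are affine over $X$, hence fundamental. So Proposition 3.4, part (2) and the Yoneda lemma show that (1.1) is an equivalence. The cover of Lemma 3.2 extends this to all such $X$ with affine diagonal.

## 5. The HKR filtration

*Proof of Theorem 1.4.* For $X$ as in Theorem 1.3, formula (1.2) follows by taking endomorphisms of the structure sheaf.

Now let $X\to X'$ be proper and representable, with $X'$ as in Theorem 1.3. Both sides of (1.2) satisfy descent along the pullback of the cover of $X'$ from Lemma 3.2. So we may assume that $X'=[Y'/G]$ is fundamental and $X=[Y/G]$. The terms of the Čech nerve of $[Y/T]\to X$ have affine diagonal and diagonalizable stabilizers. They satisfy HKR by Example 3.3 and Theorem 1.3.

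The map $q\colon\mathscr LX\to\mathscr LX'$ is proper and representable. By Lemma 3.1, the right side of (1.2) is
$$\Gamma(q^{-1}\mathscr L^\circ X',\mathcal O)=\Gamma(\mathscr L^\circ X',q_*\mathcal O).$$
Since $\mathscr L^\circ X'$ is dense and $q_*\mathcal O$ is almost perfect, this is $\mathsf{HH}(X)$.

For affine $S$, the usual HKR filtration on $\mathsf{HH}(S)$ is obtained by animating the Postnikov filtration for polynomial rings. It is multiplicative and $S^1$-equivariant. Its $i$-th step is $i$-connective, and its $i$-th graded piece is $\Gamma(S,\wedge^i\mathbb L_S)[i]$. For a chart $U=S\times BD$, put
$$\operatorname{Fil}^i\mathsf{HH}(U)=\operatorname{Fil}^i\mathsf{HH}(S)\otimes_{\mathsf{HH}(S)}\mathsf{HH}(U).$$
This is functorial in $U$ by §3.1. It is complete by connectivity, and its graded pieces are $\Omega^i(U)[i]$. Define $\operatorname{Fil}^i\mathsf{HH}(X)$ as the limit over $\mathsf{Orb}_{/X}$. Limits preserve completeness, graded pieces, products and the circle action. By (1.2), $\operatorname{Fil}^0$ is $\mathsf{HH}(X)$. ∎

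**Warning 5.1.** Even over $\mathbb Q$, the map $\mathsf{HH}\to\operatorname{gr}^0\mathsf{HH}$ has no natural section. It is an equivalence for $B\mathbb G_m$. A natural section would therefore force every pullback $\mathsf{HH}_0(B\mathbb G_m)\to\mathsf{HH}_0(\mathbb P^1)$ to factor through the line $H^0(\mathbb P^1,\mathcal O)$. But for the map classifying $\mathcal O(1)$, the image contains the independent classes $1$ and $\operatorname{ch}\mathcal O(1)$.

## 6. Examples and applications

### 6.1. Smooth quotients

Let $Y$ be a smooth affine scheme with an action of $G=GL_n$. Lemma 3.1 gives
$$\Omega^i_{\mathrm{orb}}([Y/G])=\operatorname{Tot}\Omega^i_{\mathrm{orb}}\big([(Y\times(G/T)^\bullet)/T]\big).$$
So it suffices to treat a split torus $T$ acting on a smooth affine $Y$. Choose finitely many homogeneous generators of $\mathcal O(Y)$. Let $\mathcal P$ be the finite poset of intersections of kernels of their weights, including $T$.

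**Proposition 6.1.** *There is an equivalence*
$$\Omega^i_{\mathrm{orb}}([Y/T])\simeq\lim_{H\subset H'\text{ in }\mathcal P}\Gamma\big([Y^{H'}/(T/H)],\wedge^i\mathbb L\big)\otimes_k\mathcal O(H),$$
*where the transition maps shrink $H$ and enlarge $H'$.*

*Proof.* Let $Q_{H,H'}\subset h_{[Y^{H'}/T]}$ consist of the charts for which $D\to T$ lands in $H$. We claim that $\operatorname{colim}Q_{H,H'}\to h_{[Y/T]}$ is an equivalence on connected charts.

Fix such a chart $U\to BT$, and let $H_0$ be the smallest member of $\mathcal P$ containing the image of $D$. By the co-Yoneda lemma, the fiber of the colimit over this map is $\operatorname{Map}_{BT}(U,[Y^{H_0}/T])$. Now $Y^{H_0}=Y^D$ is smooth, and its conormal bundle has no $D$-invariants. So this space is $\operatorname{Map}_{BT}(U,[Y/T])$: directly for classical $S$, and along the Postnikov tower in general.

The presheaf $Q_{H,H'}$ is covered by the chart $Y^{H'}\times BH$. The Čech nerve consists of the charts $Y^{H'}\times(T/H)^\bullet\times BH$. Applying $\Omega^i$ and totalizing gives the stated term. ∎

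In degree zero, this limit is an algebraic counterpart of Brylinski's basic relative forms; see [PPT].

**Example 6.2.** Let $T$ act on $Y=\mathbb A^r\times\mathbb G_m^s$ with weights $a_j$. For an invariant monomial $x^\nu$, let $J$ be the set of indices with $j>r$ or $\nu_j>0$. Put
$$H_\nu=\bigcap_{j\in J}\ker a_j,\qquad M_\nu=\ker\big(\mathbb Z^J\to X^*(T)\big).$$
By the Cartan model for Hodge cohomology [To], the degree $\nu$ part of the term $(H,H')$ vanishes unless $H'\subset H_\nu$. In that case it is $\wedge^i[k^J\to X^*(T/H)\otimes k]\otimes\mathcal O(H)$. By the Yoneda lemma, the limit is the value at $H=H_\nu$, where the map in brackets is split surjective. So $\Omega^i_{\mathrm{orb}}$ is concentrated in degree zero, and Theorem 1.4 gives
$$\mathsf{HH}_i([Y/T])=\Omega^i_{\mathrm{orb}}([Y/T])=\bigoplus_\nu\wedge^iM_\nu\otimes_{\mathbb Z}\mathcal O(H_\nu).$$
For the root stack $[\mathbb A^1/\mu_n]$, with coarse coordinate $z$, this yields $\mathsf{HH}_0=\mathcal O(\mu_n)\oplus zk[z]$ and $\mathsf{HH}_1=k[z]\,dz$, whether or not $n$ is invertible.

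### 6.2. Necessity of the hypotheses

*Proof of Theorem 1.5.* Sufficiency is Proposition 4.4, since condition (b) is empty for primes invertible in $k$.

Conversely, suppose that $p=\operatorname{char}k$ divides $|\pi_0G_y|$ for some $y$ with closed orbit. Consider the pairs $(y',g)$ with $y'$ in the orbit of $y$ and $g$ of order $p$ in $\pi_0G_{y'}$. They form a nonempty closed $G$-stable subset of $Z_{\bar k}$, whose image in $\mathscr LX$ is closed. No such $g$ is semisimple, whereas every geometric loop coming from a chart is. So $\exp^*$ kills the structure sheaf of a nonempty closed substack. ∎

**Example 6.3.** Let $k$ be a field. The stack $B\mathbb G_a$ is quasi-tame, and $\mathscr LB\mathbb G_a=\mathbb G_a\times B\mathbb G_a$. The coordinate $x$ of $\mathbb G_a$ is nilpotent on $\mathscr LU$ for every chart $U\to B\mathbb G_a$. So $1+x$ is invertible on the right side of (1.2), but not on the left.

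**Example 6.4.** Let $k=\mathbb Z_2[\pi]$ with $\pi^2=2$. Let $\Gamma\subset GL_2$ be the finite flat group of matrices
$$\begin{pmatrix}1+\pi x&x\\0&1\end{pmatrix},\qquad x^2+\pi x=0.$$
Its generic fiber is $\mathbb Z/2$ and its special fiber is $\alpha_2$. So $B\Gamma$ is fundamental, and each component group has order invertible at its own point. The ring $\mathsf{HH}_0(B\Gamma)=\mathcal O(\Gamma)$ is local.

Let $U=S\times BD\to B\Gamma$ be a chart with $S$ connected. If $S$ has a point of characteristic $2$, then $D\to GL_2$ is trivial there. It is then trivial everywhere, since weights are locally constant, so $x$ is nilpotent on $\mathscr LU$. Otherwise $\pi$ is invertible on $S$. In both cases the locus $x=0$ is open and closed in $\mathscr LU$.

This locus and its complement are both nonempty for $U=\operatorname{Spec}k[1/\pi]\times B\mu_2$. So the right side of (1.2) has a nontrivial idempotent, and (1.2) fails. This is why condition (a) of Definition 1.2 is imposed at points of every characteristic.
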